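\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\pp}{\operatorname{pp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\id}{\mathrm{id}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{df}[teo]{Definition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{oss}[teo]{Remark}
\newtheorem{prop}[teo]{Proposition}

\begin{document}

\title{Complex structures on real tori without holomorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Which complex structures does a real torus carry? Answering a question of Kodaira and Spencer, Catanese proved that the complex tori form a whole deformation class \cite[Theorem 2.1]{cat04}. The other known structures go back to Blanchard, Calabi and Sommese \cite{bla53,cal58,som75}. They are non constant families of complex tori over a complex torus. Thus they have holomorphic $1$-forms, meromorphic functions and vector fields, and their universal cover is $\C^n$.

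Catanese asked whether a complex structure with trivial canonical bundle on a real torus must be a complex torus, and he singled out the existence of holomorphic $1$-forms as the main difficulty \cite[Remark 2.10]{cat04}. Catanese, Oguiso and Peternell \cite{cop10} gave a positive answer for threefolds which have a non trivial Albanese torus or a non constant meromorphic function. They observed that all the known exotic structures in this dimension have such functions. Wang, Yau and Zheng \cite{wyz26} recently showed that the complex structures which are orthogonal for a flat metric are, up to finite covers, of the known kind. As far as we know, no structure of another kind had been found in any dimension.

Here we show that the topology of a torus forces none of these properties.

\medskip
{\bf Theorem 7.1}: {\it For every sufficiently large $n$ there is a complex manifold diffeomorphic to $\R^{2n}/\Z^{2n}$ which has no non zero holomorphic forms of positive degree, no non constant meromorphic functions and no non zero holomorphic vector fields. The same holds for all its finite covers. Its universal cover is not holomorphically convex.}
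\medskip

In particular the Albanese torus is a point although $b_1=2n$. The canonical bundle of these manifolds is not trivial, so Catanese's question itself remains open. We give no explicit bound for $n$.

The examples are obtained by a surgery, introduced in Section 2. A holomorphic horseshoe has two orbit spaces. One contains a compact lamination by curves, the other a compact lamination by hypersurfaces, and the two complements are the same. We replace the first lamination by the second. For a single saddle point this replaces an elliptic curve by a Hopf manifold, an operation due to Tsuji \cite{tsu84} and generalized by Viaclovsky \cite{via26}. Complex horseshoes were introduced by Hubbard and Oberste-Vorth \cite{ov87,ho95}, and Dloussky and Oeljeklaus \cite{do99} compactified orbit spaces of H\'enon maps. The new point is that, when there are several branches, the topological effects of the surgery can cancel.

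\medskip
{\bf Theorem 2.4}: {\it Surgery along an acyclic horseshoe in a complex homotopy torus of dimension $n\geq4$ yields a complex homotopy torus.}
\medskip

The rest of the paper constructs an acyclic horseshoe inside one of Blanchard's manifolds, which we review in Section 3. Section 4 gives a one dimensional model, which is branched over the base curve. Section 5 thickens it to an unbranched three dimensional system. The key is that the theta functions which generate the lattice of the fibres are at our disposal, and they absorb the one error term which the dynamics amplifies. Section 6 adds coordinates until the lamination is embedded, and Section 7 concludes the proof.

A function is called holomorphic on a compact set if it is holomorphic near it. A disc is a Jordan domain with analytic boundary.

\section{Surgery along horseshoes}

\begin{df}
A {\bf horseshoe} of dimension $n\geq 4$ consists of a finite oriented graph $\GG$, of a box $B_i=D_i\times\Delta_i$ for each vertex $i$, and of an open set $U_e\subset B_i$ with an injective holomorphic map $f_e$ on $\overline U_e$ for each edge $e:i\to j$. Here $D_i\subset\C$ is a disc with coordinate $z$, and $\Delta_i\subset\C^{n-1}$ is a polydisc with coordinates $w$. We require that
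\begin{itemize}
\item[(a)] the sets $\overline U_e$ lie in $D_i\times\overline\Delta_i$ and are disjoint;
\item[(b)] the sets $f_e(\overline U_e)$ lie in $\overline D_j\times\Delta_j$ and are disjoint;
\item[(c)] $(z\circ f_e,w)$ is biholomorphic near $\overline U_e$ and maps $U_e$ onto $D_j\times\Delta_i$.
\end{itemize}
\end{df}

Put $B=\coprod B_i$ and $U=\bigcup U_e$, and let $f:U\to B$ be the resulting injective map. The sets $B_i\setminus U$ are the {\bf pieces}. By the argument principle, $(z\circ f^l,w)$ are coordinates on each component of the domain of $f^l$. With these components as boxes, $f$ is again a horseshoe, called the $l$-th {\bf refinement}. By the Schwarz lemma, the slices $w=\mathrm{const}$ of these components, and the slices $z=\mathrm{const}$ of their images under $f^l$, have diameters tending to $0$.

Let $K^+$, resp. $K^-$, be the set of points with infinite forward, resp. backward, orbit. The closure in $B$ of the domain of $f^{l+1}$ lies in the domain of $f^l$, the same holds for the images, and the graph of $f^l$ is closed in $B\times B$. Hence the sets $K^\pm$ are closed and the orbit spaces
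$$V=(B\setminus K^+)/f,\qquad V'=(B\setminus K^-)/f$$
are Hausdorff complex manifolds. Let $\LL\subset V$ be the image of $K^-\setminus K^+$, and $\LL'\subset V'$ that of $K^+\setminus K^-$. Then
$$V\setminus\LL=V'\setminus\LL'=:V^\circ$$
is the set of finite orbits.

The spaces $V_l\subset V$ and $V'_l\subset V'$ of the $l$-th refinement consist of the orbits with more than $l$ points. Since $\overline U\cap f(\overline U)$ is compact in $B$, they are relatively compact for $l\geq2$. They form neighbourhood bases of the compact sets $\LL$ and $\LL'$.

If $V$ is an open set of a compact complex manifold $X$, we define the result of the {\bf surgery} as
$$X':=(X\setminus\LL)\cup_{V^\circ}V'.$$

\begin{prop}
$X'$ is a compact complex manifold. Every meromorphic function or holomorphic tensor field on $X'$ agrees on $X\setminus\LL$ with one on $X$ whose pull back to $B\setminus K^+$ extends to $B$.
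\end{prop}

\begin{proof}
The disjoint open sets $V_2'$ and $X\setminus\overline V_2$ separate $\LL'$ from $X\setminus V$, so $X'$ is Hausdorff. It is the union of the compact sets $\overline{V_2'}$ and $X\setminus V_2$.

The set $B_i\setminus K^-$ is connected and contains the product of $D_i$ with the complement of a compact subset of $\Delta_i$. By the theorems of Hartogs and Levi, the pull back to $B\setminus K^-$ of the given object extends to $B$. The extension is $f$-invariant, so it descends to $V$.
\end{proof}

Let now $\varphi:V\to X$ be a local biholomorphism whose restrictions to the pieces lift to the universal cover of $X$. These lifts are the vertices of a covering graph of $\GG$.

\begin{df}
We call $\varphi$ {\bf acyclic} if the abelian group with one generator $[i]$ and one relation
$$[i]=\sum_{e:\,i\to j}[j]$$
for each vertex $i$ of this covering graph is zero.
\end{df}

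Refinement does not change this group: send the generator $[e]$ of the first refinement to $[j]$, and conversely $[i]$ to $\sum_{e:i\to j}[e]$. If $\varphi$ is injective on the compact set $\LL$, it is injective on some $V_l$, and we can perform the surgery on that refinement.

\begin{teo}
Assume that $X$ is homotopy equivalent to a torus, and that $\varphi$ is acyclic and injective on $\LL$. Then $X'$ is homotopy equivalent to a torus.
\end{teo}

\begin{proof}
We may assume $V\subset X$. Unwrapping the horseshoe over the universal covers of the components of $\GG$ gives Galois covers of $V$ and $V'$ which agree over $V^\circ$. They are classified by maps $V\to\GG$ and $V'\to\GG$ which are homotopic on $V^\circ$. The homotopy pushout $Y$ of $X\setminus\LL\leftarrow V^\circ\to\GG$ is therefore also the homotopy pushout of $X\leftarrow V\to\GG$, and that of $X'\leftarrow V'\to\GG$.

Up to homotopy, $V$ is a union of planar surfaces, one for each vertex, in which the inner boundary circle indexed by $e:i\to j$ is glued to the outer boundary circle of $j$. Attach a $2$-cell to each outer circle, and then a $3$-cell to each capped planar surface. The result is homotopy equivalent to $\GG$. So $Y$ arises from $X$ by attaching $2$-cells along null homotopic loops, and equally many $3$-cells. Put $\pi=\pi_1(X)=\Z^{2n}$. The relative chain complex of the universal covers is a map between free $\Z\pi$-modules of the same rank. It is surjective by acyclicity, hence bijective. Thus $X\to Y$ is a homotopy equivalence.

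The unwrapped $V'$ is a tree of spaces, whose vertex spaces are wedges of spheres $S^{2n-3}$ and whose edge spaces are such spheres, up to homotopy. Hence $V'\to\GG$ is $(2n-3)$-connected, and so is $X'\to Y$. Thus $\pi_1(X')=\pi$, and the universal cover $\widetilde{X'}$ is $(2n-4)$-connected. For $q\leq3$, Poincar\'e duality gives
$$H_{2n-q}(\widetilde{X'},\Z)=H^q(X',\Z\pi)=H^q(\pi,\Z\pi)=0 .$$
Therefore $\widetilde{X'}$ is contractible.
\end{proof}

\section{Blanchard manifolds}

Let $W$ be a vector bundle on an elliptic curve $E$. A {\bf lattice} of $W$ is a group $\Gamma$ generated by holomorphic sections which form an $\R$-basis of every fibre. The {\bf Blanchard manifold} $X=W/\Gamma$ is diffeomorphic to a torus (cf. \cite[Section 7]{cat04}).

\begin{lem}
If $W$ is ample, all holomorphic forms and all meromorphic functions on $X$ come from $E$, and all holomorphic vector fields on $X$ are sections of $W$.
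\end{lem}

\begin{proof}
The first assertion holds because $\Lambda^pW^\vee$ has no sections for $p>0$.

A divisor dominating $E$ would define a non zero alternating form on $\Gamma$ which is semipositive of type $(1,1)$ on every fibre. Dividing by its kernel, we would get a polarized family of abelian varieties with trivial monodromy. Its period map to the Siegel half space would be constant, so $W$ would have a trivial quotient. Hence all divisors are vertical, and the second assertion follows.

Finally, the flow of a non vertical vector field would make $\det W$ invariant under all translations of $E$.
\end{proof}

\begin{lem}
Let $L$ be a line bundle of degree $\geq2$ and $W_0$ a sum of positive powers of $L$. Let $\Gamma_0$ be generated by sections $\sigma_1,\dots,\sigma_q$ of $W_0$ which are $\C$-linearly independent in every fibre. Then, in every sufficiently large rank, there is a sum $W=W_0\oplus W_1$ of positive powers of $L$ with a lattice of the form $\Gamma_0\oplus\Gamma_1$.
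\end{lem}

\begin{proof}
If $0\to S\to\hol^r\to Q\to0$ is exact, the sections $(u \bmod S,\ \bar u|_S)$, for $u\in\Z[\sqrt{-1}]^r$, form a lattice of $Q\oplus S^\vee$. Using a base point free pencil and its symmetric square, we obtain lattices of $L^m\oplus L^m$ and of $L^2\oplus L\oplus L$. It is thus enough to find one $W$. After doubling $W_0$ we may assume that $W_0$ has a lattice $\Gamma'$.

Let $b_1,\dots,b_{4q}$ be a basis of a lattice of $W_1=(L^m)^{\oplus 2q}$. For $m$ large, Serre vanishing gives $A:W_0\to W_1$ with $A\sigma_j=b_j$ for $j\leq q$. The group $\Gamma'\times 0$, the sections $(\sigma_j,b_j)$ for $j\leq q$, and the sections $(0,b_j)$ for $j>q$ generate a lattice of $W_0\oplus W_1$. Now apply the automorphism $(v,v')\mapsto(v,v'-Av)$.
\end{proof}

\section{A one dimensional model}

The graph $\GG_0$ has six vertices $T,Z,R,S_0,S_1,S_2$ and three kinds of edges:
\begin{itemize}
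\item a large number of {\bf teeth} $T\to Z$;
\item one {\bf main edge} $i\to T$ for each $i\neq T$;
\item six {\bf necks}: $Z\to R$, $\ Z\to S_2$, $\ S_0\rightleftarrows S_1$, $\ S_2\rightleftarrows S_1$.
\end{itemize}
We say that $Z,S_0$ lie on sheet $0$, that $R,S_1$ lie on sheet $1$, and that $S_2$ lies on sheet $2$. Let $\cA$ be the graph obtained by deleting the teeth and splitting $T$ into three vertices $T_0,T_1,T_2$, each main edge ending at the vertex numbered by its sheet. The relations of Definition 2.3 at the other five vertices of $\cA$ read
$$[S_1]=[T_1]+[S_0]+[S_2],\quad [S_0]=[T_0]+[S_1],\quad [S_2]=[T_2]+[S_1],$$
$$[R]=[T_1],\qquad [Z]=[T_0]+[S_2]+[R].$$
They imply
\begin{equation}\label{null}
[S_1]=-[T_0]-[T_1]-[T_2],\qquad [Z]=0 .
\end{equation}
A cochain, i.e., a function on the edges, is {\bf admissible} if its restriction to $\cA$ is a coboundary.

Let $\Omega_i\subset\C$ be the round disc with centre $a_i$ given as follows. The discs $\Omega_T$ and $\Omega_Z$ have centre $0$ and radii $2$ and $1$. The other four have radius $1/10$ and centres
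$$a_{S_1}=\tfrac32,\quad a_{S_0}=\tfrac32\sqrt{-1},\quad a_{S_2}=-\tfrac32\sqrt{-1},\quad a_R=1+\sqrt{-1}.$$
Each edge $e:i\to j$ will carry a motion $\gamma_e(x)=\tau_e\pm x$, with $\tau_e$ in a lattice $\Lambda=\alpha\Z[\sqrt{-1}]$, where $\alpha>0$ and $\alpha^2\in\pi\Q$. For the two main edges of sheet $1$ it is the translation by a real number $\tau$ close to $1/10$. For the other main edges and for the necks it is the identity. We put
$$\Omega_e=\gamma_e(\Omega_j),\qquad \psi_e(x)=\bar\tau_ex-|\tau_e|^2/2,$$
and we write $\Omega_e^+$ for a slightly larger concentric disc.

\begin{lem}
Let $\sigma_e$ be holomorphic on $\Omega^+_e$ for each $e$. Then $\sigma$ is a limit, uniformly on compact sets, of admissible cochains of polynomials. We can require that these take a given admissible value $c$ at a given point $x_0$, provided that $c_e=\sigma_e(x_0)$ whenever $x_0\in\Omega_e^+$.
\end{lem}

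\begin{proof}
For the teeth this is Runge's theorem. On $\cA$ we need polynomials $P_i$ with $P_i-P_j$ close to $\sigma_e$. The main edges form a forest whose components are the three sheets, so we can first choose the differences along them. It remains to add one polynomial to each sheet. The necks prescribe differences of these three polynomials on four disjoint discs. The prescriptions on each disc are independent, because the necks entering a vertex come from distinct sheets, different from its own. Runge's theorem applies again. In both steps it allows interpolation at $x_0$.
\end{proof}

By a {\bf model} we mean discs $D_i\subset\C$, disjoint closed discs $\overline D_e\subset D_i$ and conformal isomorphisms $g_e:\overline D_e\to\overline D_j$. Put $Q_i=\PP^1\setminus\bigcup_eD_e$, and call $\PP^1\setminus D_i$ the {\bf root disc}. For a function holomorphic near $\partial D_e$, let $\pp_e$ denote the summand of its Cauchy decomposition which is holomorphic outside $D_e$ and zero at $z=\infty$. Holomorphic weights $\mu_e$ on $\overline D_e$ define a transfer operator
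$$(\TT[\mu]u)_i=\sum_{e:\,i\to j}\pp_e(\mu_e\cdot u_j\circ g_e).$$
It acts on families of bounded holomorphic functions on small neighbourhoods of the $Q_i$ which vanish at $\infty$. It is compact, since it only uses the values of $u$ near the root discs.

\begin{prop}
There are a model on $\GG_0$, motions $\gamma_e$ as above, and the following data.
\begin{itemize}
\item[(1)] Holomorphic functions $x_i$ on $Q_i$, mapping the root disc conformally onto $\overline\Omega_i$, with $x_i=\gamma_e\circ x_j\circ g_e$ near $\partial D_e$. Their critical points are simple, and are divided into two sets $C_i^1,C_i^2$.
\item[(2)] Holomorphic functions $G_i$ on $Q_i$ such that
$$\ell_e:=G_i-G_j\circ g_e-\psi_e(x_i)$$
extends holomorphically to $\overline D_e$, with $\re\ell_e<-1/50$. All values of $\re\ell_e$ on the main edge of $R$ are smaller than all its values on the other main edges.
\item[(3)] For $\nu=1,2$, meromorphic functions $\rho_i^\nu$ on $Q_i$ without zeros, with simple poles exactly on $C_i^\nu\cup\{\infty\}$, such that $\mu_e^\nu:=\rho_i^\nu/(\rho^\nu_j\circ g_e)$ extends to a unit on $\overline D_e$.
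\item[(4)] A root of unity $\omega$ such that, setting $\omega_e=\omega$ on the teeth and $\omega_e=1$ elsewhere, $1$ is not an eigenvalue of any of
$$\TT[1],\qquad \TT[1/g'],\qquad \TT[(\omega_e\mu_e^1/\mu_e^2)^{\pm1}].$$
\end{itemize}
\end{prop}

\begin{proof}
We use two small parameters $0<\eta\leq\delta$. The symbol $o(1)$ refers to $\delta\to0$ and is uniform in $\eta$ and in the edges.

{\bf Step I. Rational functions.} Let $\chi$ be a smooth function, equal to $1$ on $[0,16]$ and to $0$ on $[25,\infty)$, with $\chi'<0$ in between. Put $F(\zeta)=\zeta\chi(|\zeta|^2)$. Index the teeth by the points $p_e$ of a square grid of mesh $\delta$ in $4<|\zeta|<5$, and set
$$F_T=\sum_e\frac{r_e}{\zeta-p_e},\quad r_e=\frac{\delta^2}{\pi}\,\frac{\partial F}{\partial\bar\zeta}(p_e);\qquad F_i=\zeta+\sum_{\text{necks }i\to j}\frac{\eta}{\zeta-a_j}\quad(i\neq T).$$
Perturb the $r_e$ slightly, so that $F_T$ has simple critical points. For $i\ne T$ the critical points of $F_i$ are $a_j\pm\sqrt\eta\,(1+o(1))$.

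The function $F_T$ is a Riemann sum for the Cauchy--Pompeiu integral of $F$. Hence $F_T=\zeta+o(1)$ on $|\zeta|\leq3$, and
\begin{equation}\label{tooth}
F_T=\frac{r_e}{\zeta-p_e}+F(p_e)+o(1)\qquad\text{for }|\zeta-p_e|\leq10|r_e|.
\end{equation}
Choose $\alpha=o(1)$, $\tau=1/10+o(1)$ and $\tau_e=F(p_e)+o(1)$. Let the sign in $\gamma_e$ alternate over the grid like the colours of a chessboard.

{\bf Step II. Straightening.} We argue as in \cite{dh85}. Choose diffeomorphisms $\iota_j$ of $\PP^1$, which are $o(1)$-close to the identity in $C^1$, equal to $F_j^{-1}$ on $\Omega_j$ dilated by $1.05$, and equal to the identity outside $\Omega_j$ dilated by $1.1$. Put $D_j=\PP^1\setminus\iota_j(\overline\Omega_j)$ and $z=1/(\zeta-a_j)$. The edges $e:i\to j$ correspond to the poles of $F_i$, the main edge to $\zeta=\infty$. The map $g_e=\iota_j\gamma_e^{-1}F_i$ is a diffeomorphism from a disc $D_e$ around this pole onto $D_j$, and it is conformal near the boundary.

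An orbit passes at most once through the set where the $g_e$ are not conformal, since the image of this set lies in $\coprod Q_j$. By pull back we thus get an invariant Beltrami coefficient of size $o(1)$ which vanishes near the $Q_i$. Let $q_i=z+O(1/z)$ be the principal solutions of the Beltrami equation \cite[Chapter V]{ahl66}. In the coordinates $q_i$ the maps $g_e$ are conformal, and $x_i=F_i\circ q_i^{-1}$ satisfies (1).

The $q_i$ tend to the identity, and at every scale they are $o(1)$-close to complex affine maps. Near a tooth, with centre $z_e$, we have more precisely
$$q_T(z)-q_T(z_e)=(z-z_e)(1+o(1))\quad\text{for } |r_e|/2\leq|\zeta-p_e|\leq\delta/3 .$$
Indeed the teeth have total area $O(\delta^2)$, so the $L^2$-norm of $\partial q_T-1$ is $o(\delta)$. This gives the assertion at the scale $\delta$. Since $q_T$ is holomorphic on $2|r_e|\leq|\zeta-p_e|\leq\delta/3$, its linear Laurent coefficient is the same at the scale $|r_e|$, and the assertion follows. From now on $z$ and $\zeta$ denote the straightened coordinates. The points $p_e$ have moved by $o(1)$, their mutual distances are still at least a fixed multiple of $\delta$, and \eqref{tooth} still holds near $\partial D_e$.

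{\bf Step III. The functions $G_i$.} Measure $u$ by its supremum on slightly enlarged root discs. A tooth contributes to $(\TT[1]u)_T$ the term
$$\pm r_e\,\frac{du_Z}{d\zeta}(0)\Big(\frac1{\zeta-p_e}+\frac1{p_e}\Big)+o(|r_e|)\|u\| .$$
Since the signs alternate, the sum is $o(1)\|u\|$. The necks contribute $o(1)\|u\|$, as their discs shrink to points. The main edges give bounded operators, and they all end at $T$. Hence $\TT[1]$ is bounded, $\|\TT[1]^2\|=o(1)$, and $1-\TT[1]$ has a uniformly bounded inverse.

Solve $u_i=(\TT[1]u)_i+\sum_e\pp_e\psi_e(x_i)$, and let $G_i$ be $u_i$ plus a constant. Then $\ell_e$ extends to $\overline D_e$. At $T$ the inhomogeneous term is, up to $o(1)$, a Riemann sum for the bounded solution of $\bar\partial G=\bar F\,\bar\partial F$ with $G(0)=0$. This solution is
$$G=\tfrac12|F|^2-\tfrac12\int_0^{|\zeta|^2}\chi^2 ,$$
and it vanishes for $|\zeta|\leq4$. Take $G_T=u_T$, which is thus $o(1)$ near the root disc. On sheets $0$ and $2$ we get $u_i=o(1)$, and on sheet $1$ we get $u_i=\tau(\zeta-a_i)+o(1)$, away from the necks. Choose the constants so that, up to $o(1)$,
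$$G_{S_0}=G_{S_2}=-\tau,\quad G_Z=-3\tau,\quad G_{S_1}=\tau\zeta-2\tau,\quad G_R=\tau\zeta-\tfrac72\tau .$$
Up to $o(1)$ we now find the following values of $\re\ell_e$.
\begin{itemize}
\item On a tooth: $G(p_e)-|\tau_e|^2/2+3\tau\leq-8+3\tau$.
\item On a neck $i\to j$: $\re(G_i-G_j)(a_j)$, computed from the formulas above. This is $-\tau$ for the necks leaving $S_1$, it is $-\tau/2$ for those entering $S_1$ or $R$, and it is $-2\tau$ for $Z\to S_2$.
\item On the main edges of $S_0,S_2,Z,S_1,R$: respectively $-\tau$, $-\tau$, $-3\tau$, $-2\tau+\tau^2/2$ and $-\frac72\tau+\tau^2/2$.
\end{itemize}
This proves (2) for small $\delta$, which we now fix.

{\bf Step IV. The remaining data.} If $d_i$ edges leave $i$, then $x_i$ has $2d_i-2$ critical points. Divide them into two halves $C^1_i$, $C^2_i$, separating the two points near each neck. Choose $z_e\in D_e$ and put
$$\hat\rho_i^\nu=\prod_e(z-z_e)\Big/\prod_{c\in C_i^\nu}(z-c).$$
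This function has winding number $1$ along $\partial D_i$ and along each $\partial D_e$. So $\hat\rho_i^\nu/(\hat\rho_j^\nu\circ g_e)$ has a logarithm. Inverting $1-\TT[1]$, we find $u$ such that $\rho_i^\nu=\hat\rho_i^\nu e^{u_i}$ satisfies (3).

Let $\eta\to0$. The two critical points near a neck are at comparable distances from it, and these distances are much larger than its diameter. So $\hat\rho_i^1/\hat\rho_i^2$ has bounded logarithms on annuli of fixed modulus around all the boundary curves. Therefore $(\mu_e^1/\mu_e^2)^{\pm1}$ stays bounded. For small $\eta$, the part of $\TT[(\mu^1/\mu^2)^{\pm1}]$ coming from the necks and main edges then has spectral radius $<1$, as in Step III. The part coming from the teeth is compact, and is multiplied by $\omega^{\pm1}$ in (4). So only finitely many $\omega$ of modulus $1$ are excluded.

Finally let $u=\TT[1/g']u$. We use Thurston's contraction argument. For holomorphic quadratic differentials $\phi_i\,dz^2$ on slight enlargements of the $D_i$, the sum $\sum_i\oint_{\partial D_i}u_i\phi_i\,dz$ is unchanged if $\phi$ is replaced by its direct image under the maps $g_e$. The direct image is a strict contraction for the $L^1$-norm, because the enlarged $D_e$ are disjoint and relatively compact in $D_i$. So all these sums vanish, each $u_i$ extends to $\PP^1$, and $u=0$.
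\end{proof}

\section{Thickening the model}

The motion $\gamma_e$ acts with weight $m$ on $\C\times\C$ by
$$(x,v)\mapsto(\gamma_ex,\ e^{m\psi_e(\gamma_ex)}v),$$
preserving the norm $|v|e^{-m|x|^2/2}$. The same formula lifts all the motions $x\mapsto\lambda\pm x$ with $\lambda\in\Lambda$. Since $\alpha^2\in\pi\Q$, the lifts of weight $1$ generate a finite extension $H_0$ of this group of motions. For every sufficiently divisible integer $M$, the translations by $M\Lambda$ form a normal subgroup of finite index. They define an ample line bundle $L$ on $E=\C/M\Lambda$.

The group $H=H_0\times\langle\omega\rangle$ acts on $E$ and on all $L^m$. It also acts on $L^k\oplus L^k$, with $\omega$ multiplying the second summand. We regard $\gamma_e$ as the element of $H$ whose second component is $\omega_e$.

A {\bf theta cochain} is an admissible cochain of sections of $L^m$, or of $L^k\oplus L^k$. As $M\to\infty$, the Poincar\'e series over $M\Lambda$ of a polynomial tends to this polynomial in the above norm, uniformly on the fundamental square centred at $0$. Restriction to smaller discs is a compact operator. So Lemma 4.1 gives, for large $M$, a linear operator $\Pi$ from bounded cochains on the $\Omega_e^+$ to theta cochains, which on given smaller discs is arbitrarily close to the restriction in operator norm.

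A {\bf collar} is a thin annular neighbourhood of $\partial D_j$, or its inverse image under $g_e$. We write $D_e^+$ and $Q_i^+$ for the unions of $D_e$ and $Q_i$ with the collars of the $\partial D_e$. Let $\Delta$ be a bidisc.

\begin{prop}
For $k$ large and $M\geq M(k)$ there are a theta cochain $\sigma$ in $L^k\oplus L^k$, injective holomorphic maps $f_e$ on $D_e^+\times\Delta$, and local biholomorphisms $\varphi_i=(x,v)$, from fixed neighbourhoods of $(\overline D_i\cap Q_i)\times\overline\Delta$ to $\C\times\C^2$, such that:
\begin{itemize}
\item[(a)] $\varphi_i=\gamma_e\circ\varphi_j\circ f_e+(0,\sigma_e(x))$ over the collar of $\partial D_e$;
\item[(b)] $\varphi_i$ is injective over every disc of radius $r_0$ in the variable $z$, where $r_0>0$ is independent of $k$;
\item[(c)] $f_e\to(g_e(z),0)$ and $x\circ\varphi_i\to x_i(z)$ uniformly as $k\to\infty$.
\end{itemize}
\end{prop}

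\begin{proof}
Put $s=e^{-k/100}$ and $\epsilon=s^{2/3}$. The collars and $\Delta$ will be shrunk finitely many times, independently of $k$.

{\bf Step I. An approximate solution.} Choose $h_i=(h_i^1,h_i^2)$ holomorphic on $Q_i$, such that $h_i^\nu$ has simple zeros on $C_i^\nu$ and double zeros at the other critical points. Choose $y_i^\nu$ meromorphic on $Q_i$, with poles only on $C_i^\nu$, such that $\rho_i^\nu+y_i^\nu(h_i^\nu)'$ is regular there. Omitting the index $i$, write $\rho=\mathrm{diag}(\rho^1,\rho^2)$ and $y=y^1w_1+y^2w_2$, and set
\begin{align*}
\Phi^0(z,w)&=\big(x,\ e^{kG}(h+s\rho w)\big),\\
\Phi(z,w)&=\Phi^0(z,w)+sy\,\big(x',\ e^{kG}(h'+kG'h)\big).
\end{align*}
The poles of $\Phi$ at the critical points cancel. Its Jacobian is $s^2e^{2kG}x'\rho^1\rho^2(1+o(1))$, which has no zeros. Away from the critical points, Taylor's formula gives
$$\Phi_i=\Phi_i^0\circ\vartheta_i,\qquad\vartheta_i=\id+O(k^2s).$$
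So $\Phi$ has property (b) there.

Near a point of $C^1$, take a coordinate $t$ with $x=\mathrm{const}+t^2$, and suppose $\Phi(t,w)=\Phi(t',w')$. Then $t^2-t'^2=O(s)$. If $|t|\geq s^{1/4}$, we have $v_2/v_1=h^2/h^1+O(ks^{3/4})$ at both points, and $h^2/h^1$ is a local coordinate. So in all cases $|t-t'|=O(s^{1/4})$. On a disc of this size, use the variables $(t,sw)$ and divide $v$ by the value of $e^{kG}$ at the centre. Then the Jacobian is bounded below, the derivatives of order $\leq2$ are bounded by a power of $k$, and the domain is convex and exponentially small. Hence the two points coincide. The case of $C^2$ is symmetric.

We look for $\varphi_i=\Phi_i\circ(\id+\xi_i)$. Here $\xi_i=(\xi_i^z,\xi_i^w)$ is holomorphic on $Q_i^+\times\Delta$, vanishes at $z=\infty$, and has supremum norm $\leq\epsilon$. Put $A_j=\vartheta_j\circ(\id+\xi_j)$. A direct computation turns (a) into
\begin{equation}\label{glue}
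f_e^\sigma\circ A_i=A_j\circ f_e,\qquad f_e^\sigma(z,w)=\big(g_e,\ \lambda_ew+(c_e-\hat\sigma_e)\circ g_e\big),
\end{equation}
where
$$\lambda_e=e^{k\ell_e}\mathrm{diag}(\mu_e^1,\ \omega_e^{-1}\mu_e^2)=O(s^2),\qquad c_e\circ g_e=s^{-1}\lambda_e\rho_i^{-1}h_i=O(s),$$
$$\hat\sigma_e=(s\rho_j)^{-1}\big(h_j+e^{-kG_j}(\gamma_e^{-1}\sigma_e)(x_j)\big).$$
As $\sigma_e$ ranges over the holomorphic functions on $\Omega_e^+$, the function $\hat\sigma_e$ ranges over all holomorphic functions on the enlarged root disc which vanish at $z=\infty$.

{\bf Step II. The choice of $\sigma$.} Fix an integer $r$ with $\epsilon^r\|\lambda_e^{-1}\|=O(s)$ for all $e$. Given $\xi$, we want $\beta_e$, holomorphic on $\overline D_j$, and $\hat\sigma_e$, both $O(\epsilon)$, such that on the collar
\begin{equation}\label{absorb}
A_j^w(z,\beta_e(z))-(c_e-\hat\sigma_e)\big(A_j^z(z,\beta_e(z))\big)=O(\epsilon^r).
\end{equation}
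For $\beta_e=\hat\sigma_e=0$ the left side is $O(\epsilon)$. Subtract the inner summand of its Cauchy decomposition from $\beta_e$ and the outer one from $\hat\sigma_e$. On a smaller collar the error is then multiplied by $O(\epsilon)$. After $r$ steps we obtain \eqref{absorb}. For fixed $k$ the resulting $\sigma$ is bounded independently of $\xi$. So, if $M$ is large, we may replace it by the theta cochain $\Pi\sigma$ and keep \eqref{absorb}.

{\bf Step III. The remaining error.} Put $f_e^\beta=(g_e,\lambda_ew+\beta_e\circ g_e)$ and
$$\Xi_e=\vartheta_i^{-1}\circ(f_e^\sigma)^{-1}\circ A_j\circ f_e^\beta .$$
This map is defined over a collar, for $w\in2\Delta$. Straighten the graph of $\beta_e$ in the source of $A_j$, and the graph of $c_e-\hat\sigma_e$ in its target, by translations in $w$. Then $A_j$ becomes $(z+a,\,w+b)$, where $a,b=O(\epsilon)$ and, along $w=0$,
$$a=\xi_j^z+O(k^2s),\qquad b=O(\epsilon^r),\qquad\partial_wb=\partial_w\xi_j^w+O(k^2s).$$
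We must conjugate this map by $(g_e,\lambda_ew)$. The matrix $\lambda_e$ is a small scalar times a bounded matrix with bounded inverse, and $\lambda_e^{-1}\lambda_e'=O(k)$. The only term amplified by $\lambda_e^{-1}$ is $b(z,0)$, and it is harmless by the choice of $r$. We obtain
$$\Xi_e=\id+\DD_e\xi+O(k^3s),$$
$$\DD_e\xi=\Big(\alpha_e,\ \big[\lambda_e^{-1}\,\partial_w\xi_j^w(g_e,0)\,\lambda_e-\alpha_e\lambda_e^{-1}\lambda_e'\big]w\Big),\qquad\alpha_e=\frac{\xi_j^z(g_e,0)}{g_e'} .$$

Every bounded holomorphic family on the sets $(Q_i^+\cap D_e^+)\times\Delta$ is uniquely a difference $\xi_i^*-\eta_e$, with $\xi_i^*$ bounded on $Q_i^+\times\Delta$ and zero at $z=\infty$, and $\eta_e$ bounded on $D_e^+\times\Delta$. Since $\Xi_e-\id=O(k\epsilon)$ on a larger domain, the contraction principle solves
$$\id+\xi_i^*=\Xi_e\circ(\id+\eta_e).$$
The solution satisfies $\xi^*=\DD\xi+O(k^3s)$, where $(\DD\xi)_i=\sum_e\pp_e\DD_e\xi$. The map $\xi\mapsto\xi^*$ is continuous, and it is compact by Montel's theorem applied to the $\Xi_e$.

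{\bf Step IV. A fixed point.} The operator $\DD$ factors through the jets $(\xi^z,\partial_w\xi^w)|_{w=0}$, and it is triangular on them. Its diagonal entries are the operators of Proposition 4.2 (4), which do not depend on $k$. The other entries are $O(k)$. Hence $(1-\DD)^{-1}=O(k^2)$, and
$$\xi\mapsto(1-\DD)^{-1}(\xi^*-\DD\xi)$$
maps the ball of radius $\epsilon$ to a ball of radius $O(k^5s)$. By Schauder's theorem it has a fixed point, and there $\xi^*=\xi$. Then $f_e=f_e^\beta\circ(\id+\eta_e)$ satisfies \eqref{glue}. After a last shrinking, $\id+\xi_i$ and $\id+\eta_e$ are injective, and all the assertions follow.
\end{proof}

\section{The embedding}

Fix a sequence $M=M(k)\to\infty$ for which Proposition 5.1 holds. Let $\GG$ be the finite cover of $\GG_0$ with vertices $(i,\gamma)$, where $\gamma\in H/M\Lambda$, and edges $(i,\gamma)\to(j,\gamma\gamma_e)$. Replacing $H/M\Lambda$ by $H$ gives an infinite graph $\GG_\infty$. The edges leaving the six vertices with a given $\gamma$ form a {\bf site}. Each site carries a copy of $\cA$. Let $\Gamma_0$ be the group of integral $1$-chains of $\GG$ modulo the cycles of these copies. It is free abelian, and we call its cochains admissible.

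Attach to the vertex $(i,\gamma)$ the map $\gamma\circ\varphi_i$, and transport $\sigma_e$ and $\Omega_e$ likewise. Use the boxes $D_i\times\Delta$, and let $U_e$ be the set where $z\circ f_e\in D_j$. Writing again $i,j$ for the vertices of $\GG$, we have maps from the pieces to the total space of $L^k\oplus L^k$, with $\varphi_i=\varphi_j\circ f_e+\sigma_e$.

By Proposition 5.1 (c), the operator $u\mapsto\sum\pp_e(u_j\circ f_e)$ tends in norm to $u\mapsto\TT[1](u|_{w=0})$. So the equation of Proposition 4.2 (2), with $f_e$ and $x\circ\varphi_i$ in place of $g_e$ and $x_i$, has solutions $G_i,\ell_e$ which tend to those of the model. The functions $e^{G_i}$, transported by $H$, are frames $J_i$ of $x^*L$ on the pieces, and
$$J_i=e^{\ell_e}\,J_j\circ f_e,\qquad\re\ell_e<-1/50 .$$

A {\bf solution of weight $m\geq 1$} consists of holomorphic functions $u_i$ on the closed pieces, holomorphic functions $b_e$ on the $\overline U_e$, and a theta cochain $\sigma$ in $L^m$, such that near the inner boundaries of the pieces
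\begin{equation}\label{sol}
b_e=e^{m\ell_e}u_i-u_j\circ f_e-\sigma_e(x)/(J_j\circ f_e)^m .
\end{equation}
A solution lets us add one coordinate $t$ to the boxes and one summand $L^m$ to the target, by the formulas
$$t\circ f_e=e^{m\ell_e}t+b_e,\qquad v=J_i^m(u_i+t).$$
The identity $\varphi_i=\varphi_j\circ f_e+\sigma_e$ persists, and so do the injectivity of the $f_e$ and Proposition 5.1 (b).

At a point with an infinite past, $t$ is the sum of a convergent series in the $b_e$. So $v$ is determined by the past, and it depends linearly on the solution. Subtracting from $u_i$ a function holomorphic on the whole box changes neither this $v$ nor $\sigma$. After such a normalization, \eqref{sol} is a Fredholm equation for $u$. Thus the pairs $(v,\sigma)$ of a given weight form a finite dimensional space.

A {\bf model solution} is a finitely supported solution of \eqref{sol} for the one dimensional model on $\GG_\infty$, in which $\sigma_e$ is only required to be holomorphic on $\overline\Omega_e$. Identifying $\overline\Omega_e$ with the root disc of $j$, we have two supplies of them.
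\begin{itemize}
\item[(A)] For one edge $e$, take $u=0$, $b_e=1$ and $\sigma_e=-J_j^m$.
\item[(B)] For one vertex $i$, take for $u_i$ any holomorphic function $h$ on $Q_i$. On the edges entering $i$, put $b_e=0$ and $\sigma_e=-hJ_i^m$. On the edges leaving $i$, split $e^{m\ell_e}h$ as $b_e+\sigma_e/J_j^m$ by the Cauchy decomposition on the sphere of $j$. In this splitting a constant is at our disposal.
\end{itemize}

\begin{lem}
Let $(u,b,\sigma)$ be a model solution of weight $m$, and let $x_k\to x_0$ in $\C$. Let $c_k$ be uniformly bounded admissible cochains on $\GG$, with values in the fibre of $L^m$ at $x_k$. Assume that $c_{k,e}\to\sigma_e(x_0)$ whenever $x_0\in\overline\Omega_e$. Then for large $k$ there are solutions $(u_k,b_k,\sigma_k)$ with $\sigma_k(x_k)=c_k$ and $(u_k,b_k)\to(u,b)$, uniformly over all vertices and edges. The same holds along any subsequence.
\end{lem}

\begin{proof}
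Choose the $\Omega_e^+$ so that $x_0\notin\overline\Omega_e$ implies $x_0\notin\overline{\Omega_e^+}$. Choose the collars so that their images are relatively compact in these discs. Let $\theta>0$. We claim that for large $k$ there are:
\begin{itemize}
\item a theta cochain $\sigma^0$ with $\sigma^0(x_k)=c_k$, which is $\theta$-close to $\sigma$ on the collars;
\item a linear operator $\Pi$, from bounded cochains on the $\Omega_e^+$ which vanish at $x_k$ (where defined) to theta cochains which vanish at $x_k$, that is $\theta$-close to the identity on the collars.
\end{itemize}
These are constructed site by site. At the finitely many sites within a large distance $d$ of $x_0$, use Lemma 4.1 with interpolation at $x_0$, and take Poincar\'e series. At the other sites take $\sigma^0=0$, and use translates of one fixed operator $\Pi$ as in Section 5; its values at $x_k$ are small when $d$ is large. Then correct the values at $x_k$ exactly, by adding an admissible cochain of multiples of the Poincar\'e series of $e^{m(\bar x_kx-|x_k|^2/2)}$. This section is bounded, has norm close to $1$ at $x_k$, and is small on the discs of the distant sites. The multiples needed are small, except for $\sigma^0$ at the distant sites, where they are bounded. The claim follows.

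For a family $u'$ on the $Q_j^+\times\Delta$, define on the enlarged root discs
$$(Au')_e=-\big(u_j'(z,0)-u_j'(z_k,0)\big)J_j^m .$$
Here $J_j$ is the frame of the model and $z_k$ is the point over $x_k$; the constant is omitted if there is no such point. We look for $u_k=u+u'$ and $\sigma_k=\sigma^0+\Pi Au'$. Equation \eqref{sol} holds if
$$u_i'=\sum_e\pp_e\Big[e^{-m\ell_e}\Big(u_{k,j}\circ f_e+\frac{\sigma_{k,e}(x)}{(J_j\circ f_e)^m}\Big)-u_i\Big].$$
In the model, $u_j'+(Au')_e/J_j^m$ is constant, so it contributes no principal part. Hence, for large $k$, both the linear part and the constant part of the right side are $O(\theta)$. This holds in the supremum norm over $\GG$, since the valences are bounded. So there is a solution $u'=O(\theta)$. Let $\theta$ tend slowly to $0$.
\end{proof}

A {\bf model point} is a vertex $i$ of $\GG_\infty$, a point $z\in D_i\cap Q_i$, and an infinite path ending at $i$. A point of $\partial D_i$ is always regarded as a point of the preceding vertex.

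\begin{lem}
Let $p\neq p'$ be model points with the same value $x_0$ of $x$. There is a model solution with $v(p)\neq v(p')$ such that $\sigma_e(x_0)=0$ whenever $x_0\in\overline\Omega_e$.
\end{lem}

\begin{proof}
We use (B) with a fixed rational function $h$ and let $m\to\infty$. We require $h$ to vanish at the point of the root disc over $x_0$, if there is one, and we choose the free constants so that $\sigma_e(x_0)=0$. All the $b_e$ tend to $0$, and so does $t$ at all points with an infinite past.

Suppose first that the pairs $(i,z)$ and $(i',z')$ differ. We may assume $|J(p)|\geq|J(p')|$. Take $h$ at the vertex $i$, with $h(z)=1$, and with $h(z')=0$ if $i'=i$. Then $v(p)/J(p)^m\to1$, while $v(p')/J(p)^m\to0$.

Otherwise the two pasts agree back to some vertex $j$, which they enter along different edges $e,e'$, at points $z_*\in D_e$ and $z_*'\in D_{e'}$. We may assume $\re\ell_e(z_*)\geq\re\ell_{e'}(z'_*)$. By Proposition 4.2 (2), the source of $e$ is not of type $R$. So some edge other than $e$ and $e'$ leaves it. Take $h$ at this source, with its only pole in the disc of that edge. Require $h(z_*)=1$, and $h(z_*')=0$ if $e'$ has the same source. Then $b_e=e^{m\ell_e}h$, and the two values of $t$ at $j$ are
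$$e^{m\ell_e(z_*)}(1+o(1))\qquad\text{and}\qquad e^{m\ell_{e'}(z'_*)}o(1).$$
They differ for large $m$. Their difference is carried to $v(p)-v(p')$ by a non zero factor.
\end{proof}

\begin{teo}
For every sufficiently large $n$ there are a Blanchard manifold $X=W/\Gamma$ of dimension $n$ with $W$ ample, a horseshoe, and an acyclic local biholomorphism $\varphi:V\to X$ which is injective on $\LL$.
\end{teo}

\begin{proof}
{\bf Step I. The horseshoe.} Fix $m_0$ with $|e^{m_0\ell_e}|<1/10$. Apply Lemma 6.1 to (A), with $x_0\notin\overline\Omega_e$ and $c_k=0$, and use the action of $H$. For large $k$ and each edge $e$, we get a solution of weight $m_0$ with $|b_e-1|<1/10$ and $|b_{e'}|<1/10$ for $e'\neq e$. Add the corresponding coordinates, with radius $2$. They make the images of the $f_e$ disjoint. Add further finitely many solutions which span all pairs $(v,\sigma)$ of weight $\leq k$, with sufficiently large radii. We now have a horseshoe, maps from its pieces to a sum $W_0$ of positive powers of $L$, and a homomorphism $\Gamma_0\to H^0(E,W_0)$.

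{\bf Step II. The lattice.} For large $k$, every admissible cochain $c$ in a fibre $L_x$ is the value $\sigma(x)$ of a solution of weight $1$. Otherwise take counterexamples $(x_k,c_k)$ with $\|c_k\|=1$. Using $H$ and passing to a subsequence, we may assume that $x_k$ and the components of $c_k$ converge. A combination of the solutions (A) has the required values at $x_0$, and Lemma 6.1 gives a contradiction.

Hence $\Gamma_0\otimes\C$ injects into every fibre of $W_0$. Take $W=W_0\oplus W_1$ and $\Gamma=\Gamma_0\oplus\Gamma_1$ from Lemma 3.2, and add one zero solution for each summand of $W_1$. The maps on the pieces now define a local biholomorphism $\varphi:V\to X=W/\Gamma$. The pieces have bounded images in $W$. After replacing $\Gamma_1$ by a large multiple, two points of these images which are congruent modulo $\Gamma$ are congruent modulo $\Gamma_0$.

The pieces lift to the universal cover of $X$. So do the copies of $\cA$, by the definition of $\Gamma_0$. By \eqref{null}, $[Z]=0$ for every lift of $Z$. Then $[T]=0$ for every lift of $T$, and the other generators vanish as well. So $\varphi$ is acyclic.

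{\bf Step III. Injectivity.} Suppose that, for infinitely many $k$, there are points $p_k\neq p_k'$ of $\LL$ with the same image. They lie over the same point $x_k\in E$, and there is $n_k\in\Gamma_0$ such that
\begin{equation}\label{coinc}
v(p_k)-v(p'_k)=\langle\sigma(x_k),n_k\rangle
\end{equation}
for the summand $L^k\oplus L^k$ and for all solutions of weight $\leq k$. This condition is invariant under $H$. So we may assume that $x_k\to x_0$, and that $p_k$ and $p_k'$, together with their pasts, converge to model points $p$ and $p'$. If a limit lies on some $\partial D_i$, we represent the corresponding sequence in the preceding box, which changes $n_k$ by an edge.

If $p\neq p'$, apply Lemma 6.1, with $c_k=0$, to the model solution of Lemma 6.2. This contradicts \eqref{coinc}. So $p=p'$.

Suppose that $n_k\neq0$ for infinitely many $k$. Then $n_k$ pairs non trivially with the indicator function of a tooth, or with the coboundary of a vertex in one copy of $\cA$. Let $c_k$ be this cochain times a unit vector of $L_{x_k}$. As in Step II, Lemma 6.1 gives, along a subsequence, convergent solutions with $\sigma_k(x_k)=c_k$. For them the left side of \eqref{coinc} tends to $0$, while the right side has norm at least $1$.

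Hence $n_k=0$ for large $k$. The points $p_k$ and $p_k'$ then lie in the same box, have nearby $z$-coordinates, and have the same image in $W$. By Proposition 5.1 (b) they are equal, a contradiction.
\end{proof}

\section{The new complex structures}

\begin{teo}
For every sufficiently large $n$ there is a complex manifold diffeomorphic to $\R^{2n}/\Z^{2n}$ which has no non zero holomorphic forms of positive degree, no non constant meromorphic functions and no non zero holomorphic vector fields. The same holds for all its finite covers. Its universal cover is not holomorphically convex.
\end{teo}

\begin{proof}
By Theorems 6.3 and 2.4 we get a homotopy torus $X'$. Every smooth homotopy torus of real dimension $\geq5$ has a finite cover diffeomorphic to the standard torus (\cite{hs69} and \cite[Section 15A]{wal70}). The cover of $X'$ corresponding to the subgroup $q\pi$, for $q\geq1$, is obtained by surgery on the corresponding cover of $X$. The latter is again a Blanchard manifold with ample bundle. These covers are cofinal, and the following arguments apply to each of them. So we write them only for $X'$.

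{\bf Functions and forms.} Consider a slice $D=D_i\times\{w\}$. The compact set $K=K^+\cap D$ is non empty and totally disconnected, and $x$ lifts to a holomorphic function $D\setminus K\to\C$. Every vertex has a path to a vertex of type $T$. So every neighbourhood of a point of $K$ contains a closed curve which some $f^l$ maps into the collar of $\partial D_T$, winding once around it. The image of this curve under $x$ has diameter at least $1$.

By Proposition 2.2 and Lemma 3.1, a non constant meromorphic function on $X'$ gives a non constant map $g:E\to\PP^1$ such that $g\circ x$ extends meromorphically to $B_i$, hence to a general slice $D$. The inverse image under $g$ of a small disc is a finite union of small sets, and $K$ does not disconnect any disc. So the oscillation of $x$ near a point of $K$ would be small, a contradiction. Similarly, a non zero holomorphic form of positive degree would be a multiple of $dx$, and then $x$ itself would extend to $D$.

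{\bf Vector fields.} A vector field on $X'$ gives a section $\xi$ of $W$ whose pull back extends to $B$. The slices $z=\mathrm{const}$ of the image of $f^l$ shrink to points. By Cauchy's estimates, along the images of the above curves, $\xi=f^l_*\xi$ is therefore tangent to the graph $f^l(D)$ up to an error tending to $0$. Now $dx(\xi)=0$, whereas $dx$ is bounded away from zero on these graphs in the collar. So $\xi$ tends to $0$ on a sequence of connected subsets of $E$ of diameter at least $1$. Hence $\xi=0$.

{\bf The universal cover.} Choose an oriented cycle of $\GG$ through a tooth, based at a vertex $i$. Its class in $\Gamma_0$ is not zero, so it defines a deck transformation of infinite order. Let $\Delta'\Subset\Delta_i$ be a polydisc such that $\overline D_i\times\Delta'$ contains the closed images of the $f_e$ entering $i$, and put $\Sigma=(\{z_0\}\times\Delta')\setminus K^-$.

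The simply connected set $B_i\setminus K^-$ lifts to $\widetilde{X'}$, and every holomorphic function on it extends to $B_i$. So the lift of $\Sigma$ lies in the holomorphic hull of the lift of $\{z_0\}\times\partial\Delta'$. On the other hand, fix $w_0\in\partial\Delta'$. For each $l\geq 1$ there is a point with $w=w_0$ whose orbit reaches $\Sigma$ after running $l$ times through the cycle. These starting points lie in a compact subset of $B_i\setminus K^-$. Hence the lift of $\Sigma$ meets the translates of one compact set by infinitely many deck transformations, and the hull is not compact.
\end{proof}

\begin{oss}
By \cite[Theorem 2.1]{cat04}, these manifolds are not deformation equivalent to complex tori. Since they have no holomorphic $1$-forms, $H^1(X',\C)$ injects into $H^1(X',\hol_{X'})$, which thus has dimension at least $2n$.
\end{oss}

\begin{oss}
The positivity of $W$ was used to contract the normal directions and to supply theta functions, and it prevents the canonical bundle from being trivial. The surgery itself has no such defect: a holomorphic volume form on $X$ whose pull back extends to $B$ without zeros gives a volume form on $X'$. This suggests the following approach to Catanese's problem.

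QUESTION: does some complex torus contain an acyclic horseshoe over whose boxes the volume form extends without zeros?
\end{oss}

\end{document}
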